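\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dual}[1]{{}^{\vee}#1}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Arthur packets in the Plancherel formula\\ for real symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Sakellaridis and Venkatesh conjectured that the Plancherel decomposition of a spherical variety is indexed by the tempered parameters of its dual group, with each fibre made up of members of an Arthur packet. We prove this for every symmetric variety over the real numbers. The dual group is taken as a subgroup of the dual of the ambient group, and the packets are those of Adams-Barbasch-Vogan. When the generic stabilizer is connected, we also express the multiplicities in terms of component groups.
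\end{abstract}

\section{Introduction}

Let $\sigma$ be an involution of a connected reductive group $G$, both defined over $\R$. Let $H$ be an $\R$-subgroup with $(G^{\sigma})^{0}\subset H\subset G^{\sigma}$, and set $X=G/H$. The Plancherel formula for $X(\R)$ is due to Delorme and to van den Ban and Schlichtkrull (\cite{Del}, \cite{BS}). It rests on the classification of discrete series by Flensted-Jensen and by Oshima and Matsuki (\cite{FJ}, \cite{OM}). The formula is indexed by real Cartan subspaces, and the dual group $\dual G$ plays no part in it.

Sakellaridis and Venkatesh proposed a description of the same space by Langlands duality. They attach to $X$ a reductive group $\dual G_{X}$ and a homomorphism $\dual G_{X}\times \mathrm{SL}_{2}(\C)\to\dual G$. The Galois action for non-split $G$ was supplied by Knop and Schalke (\cite{KS}). A tempered parameter $\phi$ of $\dual G_{X}$ thus determines an Arthur parameter $\psi_{\phi}$ of $G$. Their conjecture is that
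\begin{equation}\label{sv}
L^{2}(X)\cong\int_{\Phi(X)}^{\oplus}\cH_{\phi}\,d\phi ,
\end{equation}
where $\cH_{\phi}$ is a sum of members of the Arthur packet $\Pi_{\psi_{\phi}}$ (\cite[Conjecture 16.2.2]{SV}). Here $\Phi(X)$ is the set of $\dual G_{X}$-conjugacy classes of tempered parameters, and $d\phi$ is Lebesgue measure on each of its components. They expect a finer statement once all pure inner forms are included (\cite[Section 16.5]{SV}; see also \cite{BP}).

When $X$ is a group, (\ref{sv}) follows from the work of Harish-Chandra and Langlands. Gan and Gomez used the theta correspondence to obtain a number of cases of low rank (\cite{GG}). The closest earlier work is that of M{\oe}glin and Renard (\cite{MR}). They verify the conjecture for the discrete spectrum of the symmetric spaces of the classical real groups, one family at a time, and determine which members of the packets occur. We treat the whole spectrum of all real symmetric varieties, exceptional ones included, by a single argument.

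We write $L^{2}(X)$ for the sum of the $L^{2}$-spaces of the real points of $X$ over the pure inner forms of $G$ (Section \ref{forms}). The packets are those of \cite{ABV}. Each $\pi\in\Pi_{\psi}$ carries a non-zero representation $\tau_{\psi}(\pi)$ of the component group of the centralizer of $\psi$. Let $S_{\phi}$ be the component group of the centralizer of $\phi$ in $\dual G_{X}$. Both component groups are formed in a finite cover of $\dual G$. Let $L_{H}$ be the generic stabilizer of $G$ on $T^{*}X$, that is, the centralizer in $H$ of a Cartan subspace. We prove

\begin{thm}\label{main}
Let $\dual G_{X}^{\Gamma}\subset\dual G^{\Gamma}$ be the group of Section \ref{dualgroup}.
\begin{enumerate}
\item[(a)] There is a decomposition (\ref{sv}) in which each $\cH_{\phi}$ is a finite direct sum of members of $\Pi_{\psi_{\phi}}$. The discrete spectrum is the contribution of the parameters with finite centralizer in $\dual G_{X}$. Every irreducible representation weakly contained in $L^{2}(X)$ belongs to $\Pi_{\psi_{\phi}}$ for some $\phi\in\Phi(X)$.
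\item[(b)] Suppose $L_{H}$ is connected. Then one may take
$$\cH_{\phi}=\bigoplus_{\pi\in\Pi_{\psi_{\phi}}}\pi\otimes\Hom_{S_{\phi}}\bigl(\rho_{\phi},\tau_{\psi_{\phi}}(\pi)\bigr).$$
Here $\rho_{\phi}$, defined in (\ref{rho}), is a sum of distinct characters of the abelian group $S_{\phi}$, and has dimension at most one for almost all $\phi$. For every $\phi$, the constituents of $\cH_{\phi}$ are weakly contained in $L^{2}(X)$.
\end{enumerate}
\end{thm}

The hypothesis in (b) is the condition on stabilizers in the definition of a hyperspherical variety (\cite{BZSV}). Under it, our $\dual G_{X}$ is the dual group of \cite{SV}. When $L_{H}$ is disconnected, the group of \cite{SV} may be a finite cover of ours, and we do not discuss lifting parameters to that cover. We describe $\rho_{\phi}$ by Galois cohomology, and do not attempt to express it by root numbers.

Our treatment of component groups at singular parameters follows the comparison of L-packets by Arancibia Robert and Mezo (\cite{AM}). They match two parameterizations one torus at a time. Strong real forms are paired with characters of the component group of a dual torus, these groups are moved between tori by Cayley transforms, and the representations are identified by Hecht-Schmid identities. Our comparison has Cartan subspaces of $X$ on one side and maximal tori of $\dual G_{X}$ on the other. The pairing with strong real forms gives the multiplicities. Coherent continuation carries the description of the packets across walls, and Cayley transforms handle the singular parameters.

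The main difficulty is to show that one subgroup of $\dual G^{\Gamma}$ receives the parameters from all Cartan subspaces. Each series in the Plancherel formula involves an orientation character of $L_{H}(\R)$. On the dual side, the Weyl elements of $\dual G_{X}$ differ from those of $\dual G$ by elements of order two. We show that these two discrepancies correspond under Langlands duality. For $X=G(\C)/G(\R)$ this is the phenomenon behind Prasad's quadratic character (\cite[Sections 8 and 18]{Pra}).

Section \ref{forms} fixes the root data and the strong real forms. Section \ref{planch} restates the Plancherel formula in these terms. Section \ref{packets} describes the Arthur packets that we need, and Section \ref{dualgroup} constructs the dual group. The two sides are compared in Section \ref{comparison}, which ends with the proof of Theorem \ref{main}.

\section{Symmetric varieties and strong real forms}\label{forms}

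\subsection{Root data}

Groups and varieties are identified with their complex points. For $x\in X$, let $H_{x}$ be the stabilizer and $\sigma_{x}$ the corresponding conjugate of $\sigma$. The base point is $x_{0}$. A parabolic subgroup is \emph{$\sigma_{x}$-split} if it is opposite to its image under $\sigma_{x}$. The facts in this subsection are standard (\cite{Ara}, \cite{Vust}).

The minimal $\sigma$-split parabolic subgroups form one $H$-conjugacy class. Fix one of them, $P$, and set $L=P\cap\sigma(P)$. The group $L_{H}=L\cap H$ contains the derived group of $L$, so
$$A=L/L_{H}^{0}$$
is a torus. Fix a maximal torus $T\subset L$ and a Borel subgroup between $T$ and $P$. Let $\Phi\supset\Phi_{L}$ be the roots of $G$ and of $L$. The involution $\sigma$ fixes $\Phi_{L}$ pointwise, $-\sigma$ permutes $\Phi^{+}-\Phi_{L}$, and $\beta+\sigma\beta$ is never a root. Let $\fa^{*}$ be the $(-1)$-eigenspace of $\sigma$ in $\mathfrak{t}^{*}$. Then $X^{*}(A)=X^{*}(T)\cap\fa^{*}$. The Galois action $a_{0}$ on the based root datum commutes with $\sigma$.

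Let $W_{X}$ be the group of Weyl group elements that commute with $\sigma$ and preserve $\Phi_{L}^{+}$. It acts faithfully on $\fa^{*}$ as the Weyl group of the restricted roots. Each of its elements acts on $\fa^{*}$ as some element of $N_{H}(L)$ does. Put
$$\inv(w)=\{\beta\in\Phi^{+}:w^{-1}\beta<0\}.$$
A simple restricted root $\alpha$ determines a standard Levi subsystem $\Phi_{\alpha}\supset\Phi_{L}$ and a simple reflection $w_{\alpha}\in W_{X}$, with $\inv(w_{\alpha})=\Phi_{\alpha}^{+}-\Phi_{L}$. Lengths in the Weyl group of $G$ add along reduced words in the $w_{\alpha}$. By the classification in rank one, one of the following holds.
\begin{enumerate}
\item[(I)] There is a root $\gamma\in\Phi_{\alpha}^{+}$ with $\sigma\gamma=-\gamma$. Then $w_{\alpha}=s_{\gamma}$, and $\sigma$ acts on $\Phi_{\alpha}$ as $s_{\gamma}$.
\item[(II)] The components of $\Phi_{\alpha}$ not contained in $\Phi_{L}$ form a system of type $D_{n}$ with $n\geq2$, where $D_{2}=A_{1}\times A_{1}$. In the usual coordinates, $\sigma$ changes the sign of $e_{1}$ only.
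\end{enumerate}

Let $M\supset L$ be the standard Levi subgroup of an $a_{0}$-stable set of simple restricted roots. Let $N$ be the unipotent radical of $MP$, and $\fu$ the nilradical of the Lie algebra of $P\cap M$. Let $w_{M}\in W_{X}$ be the element with $\inv(w_{M})=\Phi(\fu)$, and set $a_{M}=w_{M}a_{0}$. We call $M$ \emph{cuspidal} if $a_{M}$ negates the restricted roots of $M$. From now on $M$ is cuspidal.

Write $\lambda_{0}\in\fa^{*}$ as $\mu+\nu$, with $a_{M}\mu=-\mu$ and $a_{M}\nu=\nu$. In what follows $\mu$ will be real and $\nu$ imaginary. We say that $\lambda_{0}$ is \emph{dominant} if $\mu$ is non-negative on the coroots of $\fu$ and $\nu/i$ is non-negative on the coroots of $N$. It is \emph{strictly dominant} if all these inequalities are strict.

\subsection{Strong real forms}

Choose an extended group $G^{\Gamma}$ and a strong real form $\delta_{0}$ with $G(\R)=G(\R,\delta_{0})$ (\cite[Chapter 2]{ABV}, \cite[Section 2]{AM}). We only consider strong real forms $\delta=g\delta_{0}$ with $\delta^{2}=\delta_{0}^{2}$. Such a $\delta$ acts on $X$ by the antiholomorphic involution $x\mapsto g\bar{x}$, with fixed set $X(\R,\delta)$. Define
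$$L^{2}(X)=\bigoplus_{\delta}L^{2}(X(\R,\delta)),$$
the sum being over $G$-conjugacy classes.

Let $\Delta_{M}$ be the set of $L$-conjugacy classes of those $\delta$ that normalize $L$, $M$ and $N$ and carry $\fu$ to its opposite. This set is finite and may be empty. Each $\delta\in\Delta_{M}$ gives $A$ the real structure defined by $a_{M}$.

\begin{lem}\label{XL}
The orbit $X_{L}=Lx_{0}$ consists of the points $x$ for which $P$ is $\sigma_{x}$-split and $P\cap\sigma_{x}(P)=L$. It is stable under every $\delta\in\Delta_{M}$.
\end{lem}

\begin{proof}
Since minimal $\sigma$-split parabolic subgroups are $H$-conjugate, $P$ is $\sigma_{x}$-split exactly when $x\in Px_{0}$. Write $x=ulx_{0}$, with $l\in L$ and $u$ in the unipotent radical of $P$. Then $P\cap\sigma_{x}(P)=uLu^{-1}$, which equals $L$ only if $u=1$. For the second assertion, $\delta P\delta^{-1}=nPn^{-1}$ for some $n\in N_{H}(L)$. The first assertion then gives $\delta X_{L}=nX_{L}=X_{L}$.
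\end{proof}

Suppose $L_{H}$ is connected. Then $X_{L}$ is an $A$-torsor defined over $\R$. Its class
\begin{equation}\label{kappa}
\kappa(\delta)\in H^{1}(\R,A)\cong\pi_{0}(\dual A^{a_{M}})^{\wedge}
\end{equation}
is trivial exactly when $X_{L}(\R,\delta)$ is non-empty. The isomorphism is Tate-Nakayama duality, as in \cite[Section 2.2]{AM}. If $\delta'=l\delta$ also represents an element of $\Delta_{M}$, then $l$ defines a class $[\delta':\delta]\in H^{1}(\R,L)$. Its image in $H^{1}(\R,A)$ is $\kappa(\delta')\kappa(\delta)^{-1}$.

\section{The Plancherel formula}\label{planch}

Let $\delta\in\Delta_{M}$, and let $\chi$ be a unitary character of $L(\R,\delta)$ such that $d\chi+\rho(\fu)$ lies in $\fa^{*}$ and is dominant. Define
$$I(\delta,\chi)=\mathrm{ind}_{(MN)(\R,\delta)}^{G(\R,\delta)}\,\mathcal{R}_{\fu}(\chi).$$
The parabolic induction is normalized. The functor $\mathcal{R}_{\fu}$ is cohomological induction in the middle degree, normalized as in \cite{KV}, so that it adds $\rho(\fu)$ to the infinitesimal character. Dominance puts $\chi$ in the weakly fair range. Hence cohomological induction vanishes in all other degrees, and $I(\delta,\chi)$ is unitary or zero (\cite{KV}).

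Let $x\in X_{L}(\R,\delta)$. Choose a Cartan involution $\theta$ of $G(\R,\delta)$ that commutes with $\sigma_{x}$ and preserves $L$ and $\fu$. Let $\fs$ be its $(-1)$-eigenspace. The maximal compact subgroup $L_{H}(\R)^{\theta}$ preserves the non-degenerate form $(Y,Y')\mapsto\langle Y,\sigma_{x}Y'\rangle$ on $\fu\cap\fs$. Its determinant on $\fu\cap\fs$ is therefore $\pm1$, and extends to a quadratic character
$$\epsilon_{x}:L_{H}(\R)\to\{\pm1\}.$$

\begin{thm}[\cite{FJ}, \cite{OM}, \cite{Vog88}, \cite{Del}, \cite{BS}]\label{plancherel}
There is an isomorphism
$$L^{2}(X)\cong\bigoplus_{M}\ \bigoplus_{\delta\in\Delta_{M}}\ \bigoplus_{x\in X_{L}(\R,\delta)/L(\R,\delta)}\ \int^{\oplus}I(\delta,\chi)\,d\chi .$$
The integral is over the unitary characters $\chi$ of $L(\R,\delta)$ that restrict to $\epsilon_{x}$ on $L_{H}(\R)$ and for which $d\chi+\rho(\fu)$ is strictly dominant. The measure is Lebesgue measure.
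\end{thm}

We explain how this statement is read off from the references. By \cite{Del} and \cite{BS}, the space $L^{2}(X(\R,\delta))$ is a sum over the conjugacy classes of pairs $(x,MN)$, where $MN$ is a real $\sigma_{x}$-split parabolic subgroup. Each term is an integral over the positive chamber. The integrand is induced from the discrete spectrum of $M(\R)/(M\cap H_{x})(\R)$, taken modulo the split centre.

By \cite{FJ} and \cite{OM}, this discrete spectrum is a sum over the conjugacy classes of Cartan subspaces, compact modulo the centre, together with a chamber. The summands are the modules $\mathcal{R}_{\fu}(\chi)$ of the theorem, some of which may be zero (\cite{Vog88}). A Cartan subspace with a chamber is the same thing as a minimal $\sigma_{x}$-split parabolic subgroup. We may conjugate the latter to $P$, and Lemma \ref{XL} then gives the stated index set.

The discrete series are usually described for connected groups. The construction commutes with automorphisms of the data, so it applies to all connected components at once, equivariantly for the component groups. It realizes a summand by distributions supported on a closed orbit in a real flag variety. Identifying these with the local cohomology module $\mathcal{R}_{\fu}(\chi)$ requires an orientation of the normal space, which is a real form of $\fu\cap\fs$. The group $L_{H}(\R)^{\theta}$ acts on the orientations by $\epsilon_{x}$. The condition on $\chi$ says that the bottom-layer character $\chi\otimes\det(\fu\cap\fs)$ is trivial on $L_{H}(\R)^{\theta}$.

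\section{Arthur packets in Adams-Barbasch-Vogan}\label{packets}

Let $\dual G^{\Gamma}=\dual G\rtimes\langle\dual\delta\rangle$, where $\dual\delta$ preserves a pinning $\{E_{s}\}$. We regard roots of $G$ as cocharacters of $\dual T$. The torus $\dual A$ is the subtorus of $Z(\dual L)$ with Lie algebra $\fa^{*}$, and $\dual L/\dual A$ is the dual group of $L_{H}^{0}$.

Let $n(w)$ be the Tits lift of a Weyl group element $w$. Then $n(ww')=n(w)n(w')$ when lengths add, and
\begin{equation}\label{tits}
n(w)\,n(w^{-1})=\prod_{\beta\in\inv(w)}\beta(-1).
\end{equation}
For $w\in W_{X}$, the element $n(w)$ preserves the pinning of $\dual L$. It therefore centralizes the principal homomorphism $\iota:\mathrm{SL}_{2}(\C)\to\dual L$ defined by that pinning, as does $\dual\delta$. Let $e$ and $h$ be the usual nilpotent and semisimple elements attached to $\iota$.

Fix a finite subgroup $J\subset Z(G)$, defined over $\R$ and containing $\delta_{0}^{2}$. A tilde denotes a preimage in the cover $\dual G^{\hat{J}}$ of \cite[Section 3]{AM}. We keep only the geometric parameters on which $\hat{J}$ acts by the character attached to $\delta_{0}^{2}$. They correspond to the representations of our strong real forms (\cite[Theorem 10.11]{ABV}).

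The L-group of $L$, for the real structure $a_{M}$, is mapped to $\dual G^{\Gamma}$ by the Adams-Johnson embedding (\cite{AJ}; see \cite[Section 4.2]{Tai} for this form of it):
$$\xi_{M}(z)=(z/|z|)^{2\rho(\fu)},\qquad \xi_{M}(j)=n(w_{M})\,\dual\delta .$$
A bounded cocycle $\phi_{L}:W_{\R}\to Z(\dual L)$ determines a unitary character $\chi$ of every $L(\R,\delta)$, $\delta\in\Delta_{M}$. It also determines the Arthur parameter
$$\psi(w,g)=\phi_{L}(w)\,\xi_{M}(w)\,\iota(g).$$
We assume that $d\chi+\rho(\fu)=\mu+\nu$ lies in $\fa^{*}$ and is dominant. Let $Z$ be the preimage of $Z(\dual L)^{a_{M}}$ in $\dual G^{\hat{J}}$. It centralizes $\psi$.

We recall the geometry attached to $\psi$. Set
$$\lambda=\mu+\nu+h/2,\qquad y=\exp(\pi i\lambda)\psi(j),\qquad \dual\theta=\mathrm{Int}(y).$$
Then $\dual\theta$ fixes $h$ and $\nu$, and negates $\mu$ and $e$. Let $\dual G_{\lambda}$ be the identity component of the centralizer of $y^{2}=\exp(2\pi i\lambda)$. Since $\nu$ is imaginary, it is central in $\dual G_{\lambda}$. Let $K$ be the preimage in the cover of $(\dual G_{\lambda})^{\dual\theta}$. Let $\fp$ be the parabolic subalgebra of $\dual{\mathfrak{g}}_{\lambda}$ on which $\mathrm{ad}\,\lambda$ is non-negative.

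The relevant part of the parameter space is the partial flag variety through $\fp$, with its $K$-action. The element $e$ is conormal to $S=K\cdot\fp$, and its orbit in the conormal bundle is open (\cite[Proposition 22.9]{ABV}). For irreducible $\pi$, let $\mathcal{P}(\pi)$ be the corresponding perverse sheaf and $d(\pi)$ the dimension of its support. By definition $\tau_{\psi}(\pi)$ is the normal Morse group of $\mathcal{P}(\pi)$ at $(\fp,e)$. It is concentrated in degree $-\dim S$ (\cite[Theorem 24.8]{ABV}). The packet $\Pi_{\psi}$ consists of the $\pi$ for which it is non-zero.

For an equivariant complex $\cF$, let $m_{\psi}(\cF)$ be the Euler characteristic of its normal Morse group, viewed as a virtual representation of $\pi_{0}(Z)$. We use the following known facts.

\begin{enumerate}
\item[(F1)] Pair a standard representation with a complex by taking the Euler characteristic of the corresponding isotypic part of the stalk. Then $\langle\pi,\mathcal{P}(\pi')\rangle$ is $(-1)^{d(\pi)}$ if $\pi=\pi'$, and is zero otherwise (\cite[Theorem 1.24]{ABV}, with the Kottwitz sign omitted). Thus $m_{\psi}$ is represented by
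$$\eta_{\psi}=\sum_{\pi}(-1)^{d(\pi)-\dim S}\,\tau_{\psi}(\pi)\otimes\pi .$$

\item[(F2)] Translation to a wall is adjoint to pullback along the projection of flag varieties. At regular infinitesimal character, the operator $1+s$ of coherent continuation is adjoint to $p_{s}^{*}p_{s*}$, where $p_{s}$ is the $\mathbb{P}^{1}$-fibration of the simple reflection $s$ (\cite[Chapters 16 and 17]{ABV}). For a noncompact imaginary root, this matches the Hecht-Schmid identity with the dual Cayley transform.

\item[(F3)] Parabolic induction from $M$ is adjoint to restriction to the parameter space of $\dual M$. In the good range, $\mathcal{R}_{\fu}$ is adjoint to restriction to the parameter space of $\dual L$, embedded by $\xi_{M}$. Both statements express induction in stages for standard representations (\cite[Proposition 26.4]{ABV}, \cite{AJ}, \cite[Chapter XI]{KV}).

\item[(F4)] For the group $L$ and the parameter $\phi_{L}\cdot\iota$, the packet consists of the character $\chi$ of each $L(\R,\delta)$. The representation $\tau_{\delta}$ of $\pi_{0}(Z)$ attached to it is one-dimensional, and $\tau_{\delta'}\tau_{\delta}^{-1}$ is the Kottwitz character of $[\delta':\delta]$. The sign in (F1) is the Kottwitz sign of $L(\R,\delta)$, which is $\tau_{\delta}(\iota(-1))$ (\cite[Chapter 27]{ABV}, \cite{Aran}, \cite{Kot83}, \cite[Section 9]{Kot90}).
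\end{enumerate}

In the good range, with integral infinitesimal character, the next proposition is the equality of Adams-Johnson packets with micro-packets (\cite{Aran}). Induction of Arthur packets is studied in far greater generality in \cite{AIMV}, and we claim no priority for the description of $\Pi_{\psi}$ as a set. We give a proof because we need the action of $\pi_{0}(Z)$. The proof computes a Morse group by a Whittaker functional, an idea that we take from the geometric Langlands program (\cite{NT}).

\begin{prop}\label{packet}
For every character $\tau$ of $\pi_{0}(Z)$,
$$\bigoplus_{\delta\in\Delta_{M},\ \tau_{\delta}=\tau}I(\delta,\chi)\ \cong\ \bigoplus_{\pi\in\Pi_{\psi}}\pi\otimes\Hom_{\pi_{0}(Z)}(\tau,\tau_{\psi}(\pi)).$$
In particular, every constituent of every $I(\delta,\chi)$ lies in $\Pi_{\psi}$.
\end{prop}

\begin{proof}
It suffices to prove
\begin{equation}\label{eta}
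\eta_{\psi}=\sum_{\delta\in\Delta_{M}}\tau_{\delta}(\iota(-1))\ \tau_{\delta}\otimes I(\delta,\chi).
\end{equation}
Indeed, all terms in the $\tau$-isotypic part of the right side have the same sign. Comparing absolute values of coefficients gives the proposition in the Grothendieck group, and both sides of the proposition are semisimple.

\emph{Step 1: slices.} All Euler characteristics take values in virtual representations of $\pi_{0}(Z)$. By the Lefschetz formula, the value at an element of $Z$ of finite order is the integral of a constructible function over its fixed points. Hence ordinary and compactly supported Euler characteristics agree. Moreover, if a torus in $K$ commutes with $Z$ and preserves a variety, then only its fixed points contribute.

For a $Z$-stable subvariety $C$ of a flag variety, with a $Z$-invariant function $f$, put
$$\mathcal{W}(C,\cF)=\chi_{c}(f^{-1}(0),\cF)-\chi_{c}(f^{-1}(1),\cF).$$
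Suppose $C$ is a normal slice to $S$ at $\fp$, is an affine space, and is contracted to $\fp$ by the one-parameter group $t^{h}$. Suppose also that $f$ is homogeneous, with differential $e$ at $\fp$. Then the first term is the Euler characteristic of the stalk at $\fp$. By homogeneity, the second is that of the Milnor fibre. Therefore
\begin{equation}\label{morse}
m_{\psi}(\cF)=\mathcal{W}(C,\cF).
\end{equation}

\emph{Step 2: reduction to $M=G$.} Let $V$ be the $(-1)$-eigenspace of $\dual\theta$ on the sum of the root spaces of $\dual{\mathfrak{g}}_{\lambda}$ on which both $\lambda$ and $\dual\theta\lambda$ are negative. It is dual to the conormal space of $S$. Since $\lambda+\dual\theta\lambda=h+2\nu$, the weights of $h$ on $V$ are negative. So (\ref{morse}) applies to $C=\exp(V)\cdot\fp$ with $f=\langle e,\cdot\rangle$.

The torus $(\dual A^{a_{M}})^{0}$ preserves $C$ and $f$, and its centralizer is $\dual M$. Its fixed set in $C$ is the corresponding slice for $\dual M$. Thus $m_{\psi}$ is the composite of restriction with the functional $m_{\psi}$ for $M$. By (F3), the identity (\ref{eta}) for $M$ implies it for $G$. Assume from now on that $M=G$.

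\emph{Step 3: Whittaker cells.} Let $\fb_{L}$ be the standard Borel subalgebra of $\dual{\mathfrak{l}}$, and $N_{L}^{-}$ the opposite maximal unipotent subgroup of $\dual L$. Let $U\subset\dual G_{\lambda}$ be the unipotent group given by the positive roots outside $\dual L$. As $M=G$, the involution $\dual\theta$ carries $U$ to its opposite. Let $f:N_{L}^{-}U\to\C$ be the homomorphism with differential $\langle e,\cdot\rangle$.

Let $\fp'$ be a parabolic subalgebra of $\dual{\mathfrak{g}}_{\lambda}$ with $\fp'\cap\dual{\mathfrak{l}}=\fb_{L}$. The stabilizer of $\fp'$ in $N_{L}^{-}U$ lies in $U$, so $f$ descends to the orbit $N_{L}^{-}U\cdot\fp'$. Write $\mathcal{W}_{\fp'}$ for the functional $\mathcal{W}$ of this orbit. If $\fb$ is a Borel subalgebra with $\fb_{L}\subset\fb\subset\fp'$, the projection $p$ between the two orbits is a bundle of affine spaces. Hence
\begin{equation}\label{pull}
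\mathcal{W}_{\fb}(p^{*}\cF)=\mathcal{W}_{\fp'}(\cF).
\end{equation}
Now let $\fb$ and $\fb'$ contain $\fb_{L}$ and be adjacent through $s$. The preimage under $p_{s}$ of the orbit of $p_{s}(\fb)$ is the disjoint union of the orbits of $\fb$ and $\fb'$. Together with (\ref{pull}), this gives
\begin{equation}\label{cross}
\mathcal{W}_{\fb}(p_{s}^{*}p_{s*}\cF)=\mathcal{W}_{\fb}(\cF)+\mathcal{W}_{\fb'}(\cF).
\end{equation}

We claim that $\mathcal{W}_{\fp}=m_{\psi}$. Set
$$C=\exp\bigl((\fn_{L}^{-})^{-\dual\theta}\bigr)\,U\cdot\fp .$$
The orbit of $\fp$ is the product of $C$ with the unipotent group $(N_{L}^{-})^{\dual\theta}\subset K$. This group preserves $f$ and commutes with $Z$, so $\mathcal{W}_{\fp}=\mathcal{W}(C,\cdot)$.

The tangent space of $C$ at $\fp$ is the sum of $(\fn_{L}^{-})^{-\dual\theta}$ and the root spaces of $U$ on which $\mu+h/2<0$. As $\mu\geq0$ on $U$, the weights of $h$ on this space are negative. Since $\dual\theta$ exchanges $U$ with its opposite, the tangent space together with $\mathrm{Lie}(K)+\fp$ spans $\dual{\mathfrak{g}}_{\lambda}$.

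It remains to compare dimensions. The roots used to define $V$ are those on which $h/2<-|\mu|$. Outside $\dual L$ they form $\dual\theta$-orbits of size two, each with exactly one member in $U$. Therefore $\dim C=\dim V=\operatorname{codim}S$. Thus $C$ is a normal slice, and (\ref{morse}) proves the claim.

\emph{Step 4: crossing walls.} For each $\delta$, take the coherent family of finite-dimensional virtual representations of $L(\R,\delta)$ through $\chi$. Apply the Euler characteristic of cohomological induction, with the sign chosen to make the middle degree positive. The result is a coherent family for $G(\R,\delta)$ (\cite[Chapter 7]{Vog81}). Sum these families with the coefficients in (\ref{eta}), and call the sum $\Theta(\lambda')$. Here $\lambda'$ runs over the translates of $\lambda$ by the root lattice of $G$. By the vanishing theorem, $\Theta(\lambda)$ is the right side of (\ref{eta}).

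We show that $\Theta(\lambda')$ represents $\mathcal{W}_{\fb}$ whenever $\fb\supset\fb_{L}$ and $\lambda'$ is regular and dominant for $\fb$. By translation, one such $\lambda'$ suffices for each $\fb$.

First let $\fb=\fb_{L}+\mathrm{Lie}(U)$ and $\lambda'=\lambda+2k\rho(\fu)$, with $k$ large. The orbit of $\fb$ is the big cell in the flag variety of $\dual L$. By Step 3 applied to $L$, the functional $\mathcal{W}_{\fb}$ is restriction to that flag variety, followed by the Morse functional for $L$. The assertion follows from (F3) and (F4).

Every other $\fb\supset\fb_{L}$ is joined to this one by a gallery that crosses no wall of $\dual L$. By (F2) and (\ref{cross}), the assertion passes from each Borel subalgebra in the gallery to the next.

Finally, choose $\fb$ with $\fb_{L}\subset\fb\subset\fp$, and translate to $\lambda$. By (F2) and (\ref{pull}), $\Theta(\lambda)$ represents $\mathcal{W}_{\fp}=m_{\psi}$. This is (\ref{eta}).
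\end{proof}

\section{The dual group}\label{dualgroup}

The group constructed in this section is the image in $\dual G$ of the dual group of Knop and Schalke, and the generators are modelled on theirs (\cite{KS}; see also \cite{Nad}). We repeat the construction because we need to compare its Weyl elements with the Tits lifts.

For $w\in W_{X}$, the involution $-\sigma$ acts on $\inv(w)$. Choose one root from each orbit of size two, and set
$$\zeta_{w}=\prod\beta(-1)\in\dual T/\dual A ,$$
the product being over the chosen roots. This is independent of the choices, because $\beta-\sigma\beta$ is a cocharacter of $\dual A$.

We attach an $\mathfrak{sl}_{2}$-triple $(E_{\alpha},H_{\alpha},F_{\alpha})$ in $\dual{\mathfrak{g}}$ to each simple restricted root $\alpha$.

In case (I), choose a palindromic reduced expression $s_{\gamma}=usu^{-1}$ with $s$ simple. Set
$$E_{\alpha}=\Ad(n(u))E_{s},\qquad F_{\alpha}=\Ad(n(u))F_{s},\qquad H_{\alpha}=\gamma .$$

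In case (II), number the simple reflections of $D_{n}$ as usual, and put $u=s_{1}\cdots s_{n-2}$. Then $w_{\alpha}=us_{n-1}s_{n}u^{-1}$, and the lengths add. Set
$$E_{\alpha}=\Ad(n(u))(E_{s_{n-1}}-E_{s_{n}}),\qquad F_{\alpha}=\Ad(n(u))(F_{s_{n-1}}-F_{s_{n}}),$$
and $H_{\alpha}=(e_{1}-e_{n})+(e_{1}+e_{n})$.

In both cases $H_{\alpha}\in\fa^{*}$, and $E_{\alpha}$ and $F_{\alpha}$ are weight vectors for $\dual A$. Let $\dot{n}_{\alpha}$ be the standard Weyl element of the triple. Up to $\dual A$, it is the square of the Cayley element used in \cite[Section 4]{AM}.

\begin{lem}\label{rankone}
The triple centralizes the image of $\iota$, and $\dot{n}_{\alpha}\in\zeta_{w_{\alpha}}n(w_{\alpha})\,\dual A$.
\end{lem}

\begin{proof}
Consider case (I), and let $\beta\in\Phi_{L}$. Then $\beta$ is orthogonal to $\gamma$. If $\dual\gamma+\dual\beta$ were a coroot, then $\beta'=(\gamma+\beta)/2$ would be a root with $\beta'+\sigma\beta'=\beta$. This is impossible, so the triple centralizes the derived group of $\dual L$.

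The set $\inv(s_{\gamma})$ is the disjoint union of $\inv(u)$, $\{\gamma\}$ and $-s_{\gamma}\inv(u)$. Since $\sigma=s_{\gamma}$ on $\Phi_{\alpha}$, the set $\inv(u)$ represents the orbits of size two. By (\ref{tits}),
$$n(w_{\alpha})=n(u)n(s)n(u)^{-1}\cdot n(u)n(u^{-1})\in\dot{n}_{\alpha}\,\zeta_{w_{\alpha}}\dual A .$$

Consider case (II). For $n=2$ the first assertion is clear. Let $n\geq3$. Then $[h,E_{\alpha}]=0$, and $[e,E_{\alpha}]$ lies in the root space of $e_{1}+e_{n-1}$. The pinned automorphism of $D_{n}$ that exchanges the last two nodes acts trivially on this root space. It also fixes $e$ and $n(u)$, and it negates $E_{\alpha}$. Hence $[e,E_{\alpha}]=0$, and $E_{\alpha}$ centralizes the image of $\iota$. The same argument applies to $F_{\alpha}$.

The orbits of $-\sigma$ in $\inv(w_{\alpha})$ are the pairs $\{e_{1}\pm e_{k}\}$. They are represented by $\inv(u)=\{e_{1}-e_{k}:2\leq k\leq n-1\}$ together with $e_{1}+e_{n}$. We have
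$$\dot{n}_{\alpha}=n(u)\,n(s_{n-1})\,n(s_{n})^{-1}\,n(u)^{-1}.$$
Using (\ref{tits}) for $u$ and for $s_{n}$, we again obtain $n(w_{\alpha})\in\dot{n}_{\alpha}\zeta_{w_{\alpha}}\dual A$.

In both cases $-w_{\alpha}$ permutes $\inv(w_{\alpha})$ and commutes with $\sigma$. So $\zeta_{w_{\alpha}}$, whose square is trivial, is fixed by $w_{\alpha}$ and may be moved to the left.
\end{proof}

Let $\dual G_{X}$ be the subgroup generated by $\dual A$ and the images of $\mathrm{SL}_{2}(\C)$ defined by these triples.

\begin{prop}\label{dualprop}
The group $\dual G_{X}$ is connected and reductive, with maximal torus $\dual A$ and Weyl group $W_{X}$. It is normalized by $\dual\delta$, and
$$\dual G_{X}^{\Gamma}=\dual G_{X}\rtimes\langle\dual\delta\rangle$$
centralizes the image of $\iota$. The coset of $\dual A$ in $\dual G_{X}$ that represents $w\in W_{X}$ is $\zeta_{w}n(w)\dual A$.
\end{prop}

\begin{proof}
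Let $\alpha\neq\alpha'$. The sum of a $\dual T$-weight occurring in $E_{\alpha}$ and one occurring in $F_{\alpha'}$ has coefficients of both signs. Hence $[E_{\alpha},F_{\alpha'}]=0$. The Serre relations now follow from the finite-dimensional representation theory of $\mathfrak{sl}_{2}$. The associated reflections of $\fa^{*}$ are the $w_{\alpha}$, which proves the first assertion.

The lines $\C E_{\alpha}$ and $\C F_{\alpha}$ depend only on the pinning and on $\sigma$, so $\dual\delta$ permutes them. Lemma \ref{rankone} shows that $\dual G_{X}$ centralizes the image of $\iota$.

If lengths add, then $\inv(ww')$ is the disjoint union of $\inv(w)$ and $w\inv(w')$, and so $\zeta_{ww'}=\zeta_{w}\,w(\zeta_{w'})$. The last assertion follows from Lemma \ref{rankone} by induction on the length.
\end{proof}

The element $\dual\delta$ need not preserve a pinning of $\dual G_{X}$, because of the minus sign in case (II). For a tempered parameter $\phi:W_{\R}\to\dual G_{X}^{\Gamma}$, we define $\psi_{\phi}(w,g)=\phi(w)\iota(g)$.

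\section{The comparison of the two sides}\label{comparison}

A tempered parameter $\phi$ is \emph{of type $M$} if $\phi(\C^{\times})\subset\dual A$ and $\phi(j)$ normalizes $\dual A$, acting on it by $a_{M}$. Then
$$\phi(z)=z^{\mu+\nu}\,\bar{z}^{-\mu+\nu},$$
with $\mu$ real and $\nu$ imaginary. We call $\phi$ dominant, or strictly dominant, if $\mu+\nu$ is.

For any tempered $\phi$, let $D_{\phi}$ be the centralizer of $\phi(\C^{\times})$ in $\dual G_{X}$. It is a Levi subgroup, and $\phi(j)$ acts on it as an involution. The fixed points of this involution form the centralizer of $\phi$.

\begin{lem}\label{normal}
Given a $\phi(j)$-stable maximal torus of $D_{\phi}$, some element of $\dual G_{X}$ conjugates it to $\dual A$, and conjugates $\phi$ to a dominant parameter of some type $M$. The torus has no real roots in $D_{\phi}$ exactly when $\mu$ is positive on all coroots of $\fu$. Two strictly dominant parameters are $\dual G_{X}$-conjugate only if they have the same type and are $\dual A$-conjugate.
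\end{lem}

\begin{proof}
Conjugate the torus to $\dual A$, and let $a\in W_{X}a_{0}$ be the action of $\phi(j)$. Order the restricted roots lexicographically by their values on four vectors: $\nu/i$, a generic real vector fixed by $a$, $\mu$, and a generic real vector negated by $a$. Conjugate this order to the standard one.

The roots that vanish on the fixed space of $a$ then define a standard Levi subgroup $M$. The involution $a$ negates these roots and permutes the other positive roots. Hence $a=a_{M}$, and $\phi$ is dominant. The real roots in $D_{\phi}$ are the roots coming from $M$ that vanish on $\mu$. If $\phi$ is strictly dominant, then $D_{\phi}=\dual A$, and the chamber is determined by $\phi$.
\end{proof}

Every reductive group with an involution has a stable maximal torus without real roots. So every $\phi$ is conjugate to a dominant parameter with $\mu$ positive on the coroots of $\fu$. We call such a conjugate a \emph{normal form} of $\phi$. The components of $\Phi(X)$ are obtained from normal forms by varying $\nu$. Consequently the strictly dominant parameters, taken modulo $\dual A$, form a subset of $\Phi(X)$ of full measure.

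\subsection{A comparison of characters}

Let $\phi$ be of type $M$. By Proposition \ref{dualprop},
\begin{equation}\label{phij}
\phi(j)\in\zeta_{w_{M}}\,\xi_{M}(j)\,\dual A .
\end{equation}
Both $\phi(j)$ and $\xi_{M}(j)$ centralize $e$. Their quotient lies in $\dual T$, and is therefore central in $\dual L$. Also $\xi_{M}(\C^{\times})\subset\dual A$, because $\sigma$ negates $2\rho(\fu)$. Hence $\phi=\phi_{L}\xi_{M}$ for a bounded cocycle $\phi_{L}$ with values in $Z(\dual L)$. Let $\chi_{\phi}$ be the corresponding character of $L(\R,\delta)$. Then $d\chi_{\phi}+\rho(\fu)=\mu+\nu$. For dominant $\phi$, the parameter $\psi_{\phi}$ is one of those studied in Section \ref{packets}.

\begin{prop}\label{sign}
Let $\delta\in\Delta_{M}$ and $x\in X_{L}(\R,\delta)$.
\begin{enumerate}
\item[(a)] For every $\phi$ of type $M$, the characters $\chi_{\phi}$ and $\epsilon_{x}$ agree on $L_{H}^{0}(\R)$.
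\item[(b)] Conversely, every unitary character of $L(\R,\delta)$ that agrees with $\epsilon_{x}$ on $L_{H}^{0}(\R)$ is of the form $\chi_{\phi}$. The number of $\dual A$-conjugacy classes of such $\phi$ is the index of the image of $L(\R,\delta)$ in $A(\R)$.
\end{enumerate}
\end{prop}

\begin{proof}
The parameter of the restriction of $\chi_{\phi}$ to $L_{H}^{0}(\R)$ is the image of $\phi_{L}$ in $Z(\dual L)/\dual A$. It is trivial on $\C^{\times}$, and by (\ref{phij}) it takes the value $\zeta_{w_{M}}$ at $j$. Thus both characters are trivial on the identity component of $L_{H}^{0}(\R)$.

By Matsumoto's theorem (\cite{Mat}), the component group is generated by the elements $b(-1)$, where $b$ is a cocharacter of a $\theta$-stable maximal split torus of $L_{H}^{0}$. Let $\fu_{k}$ be the subspace of $\fu$ on which $b$ has weight $k$, and set
$$r=\sum_{k>0}k\dim\fu_{k}.$$
We show that both characters take the value $(-1)^{r}$ at $b(-1)$.

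The character $\chi_{\phi}\circ b$ of $\R^{\times}$ has a parameter that is trivial on $\C^{\times}$. Its value at $j$ is $(-1)^{\sum\langle\beta,b\rangle}$, the sum being over the roots chosen in the definition of $\zeta_{w_{M}}$. Here we conjugate $b$ into $T$ by an element of $L$. Since $\sigma b=b$, the roots $\beta$ and $-\sigma\beta$ take opposite values on $b$. In particular, a root fixed by $-\sigma$ vanishes on $b$. Choosing $\langle\beta,b\rangle\geq0$ in each pair gives $\chi_{\phi}(b(-1))=(-1)^{r}$.

On the other side, $\theta$ preserves $\fu$ and inverts $b$. It therefore exchanges $\fu_{k}$ with $\fu_{-k}$. For $k>0$, the space $(\fu_{k}\oplus\fu_{-k})\cap\fs$ has dimension $\dim\fu_{k}$, and $b(-1)$ acts on it by $(-1)^{k}$. The element $b(-1)$ acts trivially on $\fu_{0}$. Hence $\epsilon_{x}(b(-1))=(-1)^{r}$, which proves (a).

For (b), we first check that a parameter of type $M$ exists. Let $g\in\dual G_{X}^{\Gamma}-\dual G_{X}$ normalize $\dual A$ and act on it by $a_{M}$. Then $g^{2}\in\dual A^{a_{M}}$. Every element of this group has the form $t\,a_{M}(t)\,\omega(-1)$, with $t\in\dual A$ and $\omega$ a cocharacter negated by $a_{M}$. Writing $g^{2}$ in this way, we may take $\phi(z)=\omega(z/|z|)$ and $\phi(j)=t^{-1}g$.

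By the Langlands correspondence for tori, the $\dual A$-conjugacy classes of parameters of type $M$ form a torsor under the group of unitary characters of $A(\R)$. Twisting $\phi$ by such a character multiplies $\chi_{\phi}$ by its pullback to $L(\R,\delta)$. Now $L(\R,\delta)/L_{H}^{0}(\R)$ is an open subgroup of finite index in $A(\R)$. Assertion (b) follows from (a).
\end{proof}

For example, take $X=\mathrm{SO}(p,q)/\mathrm{SO}(p-1,q)$ with $p+q=2n+1$, and a compact Cartan subspace. Then $\epsilon_{x}$ is the spinor norm character of $\mathrm{SO}(p-2,q)$, and $\zeta_{w_{M}}$ is $-1\in\mathrm{Sp}(2n-2,\C)$.

\subsection{A comparison of component groups}

In this subsection $L_{H}$ is connected. For $\phi$ of type $M$, write
$$S_{M}=\pi_{0}\bigl(\widetilde{\dual A^{a_{M}}}\bigr).$$
This group maps to $\pi_{0}(Z)$ and to $S_{\phi}$. Both maps are compatible with the maps to the component group of the centralizer of $\psi_{\phi}$.

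\begin{lem}\label{eps}
If $\Delta_{M}$ is non-empty, there is a character $\varepsilon_{M}$ of $S_{M}$ such that $\tau_{\delta}|_{S_{M}}=\varepsilon_{M}\,\kappa(\delta)$ for all $\delta\in\Delta_{M}$.
\end{lem}

\begin{proof}
The Kottwitz pairing is functorial for $L\to A$. By (F4), the restriction of $\tau_{\delta'}\tau_{\delta}^{-1}$ to $S_{M}$ is thus the character attached to the image of $[\delta':\delta]$ in $H^{1}(\R,A)$. This image is $\kappa(\delta')\kappa(\delta)^{-1}$.
\end{proof}

Now let $\phi$ be a normal form of type $M$. If $\phi$ is not strictly dominant, $S_{\phi}$ may be larger than $S_{M}$. We compare the two groups as in \cite[Section 5.1]{AM}. Starting from $\dual A$, apply Cayley transforms through noncompact imaginary roots of $D_{\phi}$ until none is left. The result is a $\phi(j)$-stable maximal torus ${}^{d}A\subset D_{\phi}$ which is maximally split. By Lemma \ref{normal}, it gives a dominant conjugate $\phi^{d}$ of $\phi$, of some type $M^{d}$. We identify $S_{\phi^{d}}$ with $S_{\phi}$ through this conjugation.

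\begin{lem}\label{cayley}
The map $S_{M}\to S_{\phi}$ is injective, and the map $S_{M^{d}}\to S_{\phi}$ is surjective. In particular, $S_{\phi}$ is abelian. If $\phi$ is strictly dominant, then $S_{M}=S_{\phi}$.
\end{lem}

\begin{proof}
The torus $\dual A$ has no real roots in $D_{\phi}$. Hence $(\dual A^{a_{M}})^{0}$ is a maximal torus of the centralizer of $\phi$, and the same holds in the cover. A maximal torus of a connected reductive group is its own centralizer, which gives injectivity.

The fixed points of a maximally split torus meet every component of the fixed points of the involution (\cite[Lemma 12.10]{ABV}, \cite[Section 3]{AM}). This gives surjectivity, also in the cover. The group $S_{M^{d}}$ is abelian, since the preimage of $\dual A$ lies in a torus of $\dual G^{\hat{J}}$. Finally, if $\phi$ is strictly dominant, then $D_{\phi}=\dual A$.
\end{proof}

Define
\begin{equation}\label{rho}
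\rho_{\phi}=\mathrm{Ind}_{S_{M}}^{S_{\phi}}\,\varepsilon_{M},
\end{equation}
with $\rho_{\phi}=0$ if $\Delta_{M}$ is empty. By Lemma \ref{cayley}, $\rho_{\phi}$ is a sum of distinct characters. It has dimension at most one when $\phi$ is strictly dominant.

\begin{prop}\label{fibre}
Let $\phi$ be a normal form of type $M$. The following representations are isomorphic.
\begin{enumerate}
\item[(a)] The sum of the $I(\delta,\chi_{\phi})$ over the $\delta\in\Delta_{M}$ for which $X_{L}(\R,\delta)$ is non-empty.
\item[(b)] The sum $\bigoplus_{\pi\in\Pi_{\psi_{\phi}}}\pi\otimes\Hom_{S_{\phi}}(\rho_{\phi},\tau_{\psi_{\phi}}(\pi))$.
\item[(c)] The sum of the $I(\delta,\chi_{\phi^{d}})$ over the $\delta\in\Delta_{M^{d}}$ for which $\tau_{\delta}|_{S_{M^{d}}}$ is the pullback of a constituent of $\rho_{\phi}$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\Delta_{M}$ is empty, all three are zero. Otherwise, by (\ref{kappa}) and Lemma \ref{eps}, the condition in (a) says that $\tau_{\delta}|_{S_{M}}=\varepsilon_{M}$. Sum Proposition \ref{packet} over the characters $\tau$ that restrict to $\varepsilon_{M}$. This identifies (a) with
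$$\bigoplus_{\pi}\pi\otimes\Hom_{S_{M}}(\varepsilon_{M},\tau_{\psi_{\phi}}(\pi)),$$
which is (b) by Frobenius reciprocity.

By Lemma \ref{cayley}, the multiplicity of a character of $S_{\phi}$ in $\tau_{\psi_{\phi}}(\pi)$ may be computed after pulling back to $S_{M^{d}}$. Since $\rho_{\phi}$ is multiplicity-free, Proposition \ref{packet} applied to $\phi^{d}$ identifies (b) with (c).
\end{proof}

The isomorphism between (a) and (c) is a Hecht-Schmid identity for $X$. At a singular parameter, it decomposes the induced representations in the Plancherel formula into limits attached to the Cayley-transformed torus.

\subsection{The proof of Theorem \ref{main}}

Fix $M$, $\delta$ and $x$ as in Theorem \ref{plancherel}. By Proposition \ref{sign}, every character $\chi$ in the corresponding integral is $\chi_{\phi}$ for some parameter $\phi$ of type $M$. This parameter is strictly dominant, since it has the same $\mu+\nu$ as $\chi$. On both sides a connected family is obtained by varying $\nu$. We may therefore choose, for each connected family of characters, one connected family of parameters that maps onto it bijectively and preserves Lebesgue measure.

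Let $\cH_{\phi}$ be the sum of the $I(\delta,\chi_{\phi})$ over the pairs $(\delta,x)$ for which $\phi$ has been chosen. There are finitely many such pairs. By Lemma \ref{normal}, the strictly dominant parameters modulo $\dual A$ form a subset of full measure in $\Phi(X)$. Theorem \ref{plancherel} thus becomes (\ref{sv}). By Proposition \ref{packet}, each $\cH_{\phi}$ is a finite sum of members of $\Pi_{\psi_{\phi}}$.

The discrete spectrum comes from the families of dimension zero. These are the families for which $a_{M}$ has no non-zero fixed vector in $\fa^{*}$. Equivalently, the centralizer of $\phi$ in $\dual G_{X}$ is finite.

Let $\pi$ be irreducible and weakly contained in $L^{2}(X)$. Then $\pi$ is a limit of constituents of representations $I(\delta_{k},\chi_{\phi_{k}})$, with $\phi_{k}$ strictly dominant. Their infinitesimal characters converge, so the $\mu_{k}$ and the $\nu_{k}$ are bounded. After passing to a subsequence, we may assume that $\delta_{k}=\delta$, that the $\phi_{k}$ lie in one family, and that they converge to a dominant parameter $\phi$.

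In the compact picture, the operator of a test function that is finite on both sides under a maximal compact subgroup depends continuously on $\nu$ in norm. Hence $\pi$ is weakly contained in $I(\delta,\chi_{\phi})$. This representation has finite length, so $\pi$ is one of its constituents. By Proposition \ref{packet}, $\pi\in\Pi_{\psi_{\phi}}$. This proves (a).

Now suppose that $L_{H}$ is connected, and fix $\delta\in\Delta_{M}$. The set $X_{L}(\R,\delta)$ is either empty or an $A(\R)$-torsor. In the second case, the number of $L(\R,\delta)$-orbits on it is the index of the image of $L(\R,\delta)$ in $A(\R)$. By Proposition \ref{sign}, the character $\epsilon_{x}$ is the same for all orbits, and this index is also the number of parameters lying over each $\chi$. We may therefore make the choices above so that each strictly dominant $\phi$ is used exactly once for $\delta$.

With these choices, $\cH_{\phi}$ is the representation in Proposition \ref{fibre}(a). On the remaining set of measure zero, we fix a normal form for each class and define $\cH_{\phi}$ by the same formula. Proposition \ref{fibre} gives the expression for $\cH_{\phi}$ in the theorem, and Lemma \ref{cayley} gives the properties of $\rho_{\phi}$.

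Finally, every normal form is a limit of strictly dominant parameters of the same type. The matrix coefficients of $I(\delta,\chi_{\phi})$ are continuous in $\nu$, so every $\cH_{\phi}$ is weakly contained in $L^{2}(X)$. This proves (b). \qed

\end{document}
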